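\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathcal C}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\w}{\mathbf e}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Metastability of Smooth Interval Maps at a Crisis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study smooth interval maps with critical points and several ergodic invariant densities, under a summability condition on the critical orbits. A smooth perturbation of size $\eps$ may have attracting cycles and no invariant density. We prove nevertheless, without excluding any parameter, that orbits leave a leaking attractor after an asymptotically exponential time of order $\eps^{-1/2}$ and move between the attractors as an explicit Markov chain. This establishes the one-dimensional crisis law of Grebogi, Ott and Yorke. We then consider transversal unfoldings of Collet--Eckmann maps with polynomial recurrence whose chain has one stationary law. For a set of parameters of density one, the perturbed map has a unique invariant density, which is $L^1$-close to the corresponding mixture of the unperturbed densities. The weights can oscillate in $\log\eps$, so this density need not converge.
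\end{abstract}
\maketitle

\section{Introduction}
A system with several attractors becomes \emph{metastable} when a perturbation opens small passages, or \emph{holes}, between them. Two questions arise. What is the law of the transitions? Which mixture of the old invariant measures does the new system select?

For piecewise expanding interval maps both answers are known. Gonz\'alez-Tokman, Hunt and Wright \cite{GHW} showed that the measures of the holes determine the mixture. Dolgopyat and Wright \cite{DW} showed that the transitions converge to a Markov chain. See \cite{KL} for a spectral approach and \cite{KB,MV} for recent developments. Bahsoun and Vaienti \cite{BV} carried the first result to a non-uniformly hyperbolic example with a neutral fixed point. There, a single inducing domain makes every perturbed map uniformly expanding.

In smooth families, holes are typically opened by critical points. A critical value that lay on the edge of an attractor is pushed across it. Grebogi, Ott and Yorke called this a \emph{crisis} and predicted residence times of order $\eps^{-1/2}$ \cite{GOY,GORY}. In the quadratic family a crisis occurs at every band merging and at the end of every periodic window. Rigorous results exist for holes and rare events of a \emph{fixed} Collet--Eckmann map \cite{BDM,FF}. Square root asymptotics are also known for the dimension of the hyperbolic repeller just beyond the Chebyshev parameter \cite{J}. To our knowledge, neither question above has been answered when the critical orbits continue to take part in the dynamics after the crisis.

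In this paper we answer both (Theorem \ref{main}). The number of attractors and their relative position are arbitrary. We find the law of the transitions for \emph{every} small parameter, and the invariant density for \emph{most} small parameters. For two attractors that touch, the weights obey a hole ratio formula as in \cite{BV,GHW}. In general the holes are fractal, and the weights may have no limit.

The obstacle is the failure of statistical stability. In the quadratic family, maps with an attracting cycle and no invariant density are dense \cite{GS,Ly}, so no inducing scheme can make all the perturbed maps expanding. For unimodal maps with one attractor, stability holds along suitable parameter sets \cite{BBS,Fr,T2}. Dobbs and Korepanov \cite{DK} proved that near a unimodal Misiurewicz map it holds for all parameters up to times $o(\eps^{-1})$, and that it fails at times of order $\eps^{-1}$.

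Our situation differs in two ways. Critical orbits may be recurrent. Moreover, an $L^1$ estimate is not enough, since the flux through a hole of width $\sqrt\eps$ depends on the \emph{value} of the evolving density at the critical point. We control this value by an equicontinuity estimate for an induced system that is cut off near the critical points. We borrow bound periods and parameter exclusion from Benedicks and Carleson \cite{BC}, and the distortion and transversality sums from Tsujii \cite{T1}. Variation estimates for such induced maps appear in \cite{ALV}, and smooth cut-offs and truncated towers in \cite{BS,BBS}.

Section 2 describes the maps, their perturbations and their holes. Section 3 constructs the induced system and proves the equicontinuity estimate. Section 4 states the main result, and Section 5 proves it. The Appendix contains the parameter exclusion.

\medskip
\noindent{\bf Notation.} Lebesgue measure is $m$, and a density is a nonnegative function of integral one. The transfer operator of $T_\eps$ is $P_\eps$, and $P=P_0$. We write $a\lesssim b$ if $a\le Cb$ with a uniform constant $C$, and $a\approx b$ if $a\lesssim b\lesssim a$. We use the following elementary fact.

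\smallskip
\noindent{\bf (F)} If $F_k\to F$ in $C^1$ on a compact interval, $F'$ has finitely many zeros, and $g_k\to g$ in $L^1$, then $(F_k)_*(g_km)\to F_*(gm)$ in total variation.

\smallskip
\noindent It suffices to check this for continuous $g$ supported away from those zeros and the endpoints. In particular $(\eps,g)\mapsto P_\eps g$ is continuous into $L^1$. Recall also that strong convergence of uniformly bounded operators is uniform on compact sets.

\section{A metastable smooth map}
\subsection{The smooth system}
Let $T:[0,1]\to[0,1]$ be $C^\infty$, with critical set $\C\neq\emptyset$. For $c\in\C$ put $D_n=|DT^n(Tc)|$ and $d_n=\dist(T^{n+1}c,\C)$. We assume throughout:

\smallskip
\noindent{\bf (A1)} $T\{0,1\}\subset\{0,1\}$, $\C\subset(0,1)$, $T''\ne0$ on $\C$, and all periodic points are hyperbolic repelling.

\noindent{\bf (A2)} $\sum_{n\ge0}d_n^{-1}D_n^{-1/2}<\infty$ for every $c\in\C$.

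\noindent{\bf (A3)} Every ergodic absolutely continuous invariant probability is mixing.

\smallskip
Condition (A3) is a normalisation. Conditions (A1) and (A2) pass to iterates, and the proof of the next lemma shows that some iterate satisfies (A3). For times much longer than $\eps^{-1/2}$ we strengthen (A2) to

\smallskip
\noindent{\bf (A2$'$)} There are $\lambda>0$ and $\nu\ge0$ with $D_n\gtrsim e^{\lambda n}$ and $d_n\gtrsim(n+1)^{-\nu}$ for every $c\in\C$.

\smallskip
\noindent This holds for Misiurewicz maps, and for almost every quadratic map without an attracting cycle \cite{AM}.

\begin{lemma}\label{attr}
The map $T$ has finitely many ergodic invariant densities $h_1,\dots,h_\ell$. The support of $h_i$ is an interval $I_i=T(I_i)$ with non-critical endpoints. The basins $\B_i=\bigcup_nT^{-n}I_i$ partition $[0,1]$ mod $0$, and for $g\in L^1$
$$P^ng\to\Pi g:=\sum_i\Big(\int_{\B_i}g\Big)h_i\quad\text{in }L^1 .$$
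For $c\in\C\cap I_i$ the limit $h_i(c):=\lim_{s\to0}\frac1{2s}\int_{c-s}^{c+s}h_i$ exists in $(0,\infty)$.
\end{lemma}
Most of this is known; see \cite{BRSS}. We give a proof at the end of Section 3.

\subsection{Perturbations of the smooth system}
Let $T_\eps:[0,1]\to[0,1]$, for small $\eps\ge0$, be any family that is $C^\infty$ in $(\eps,x)$ and has $T_0=T$. Each $c\in\C$ continues to a critical point $c_\eps=c+O(\eps)$. With $X=\partial_\eps T_\eps|_{\eps=0}$, put
$$\tau_c=\sum_{n\ge0}\frac{X(T^nc)}{DT^n(Tc)} .$$
Only our result on invariant densities needs the transversality condition

\smallskip
\noindent{\bf (B)} $\tau_c\ne0$ for every $c\in\C$.

\subsection{Holes in the smooth system}
Let $\C_i$ be the set of $c\in\C\cap I_i$ with $T^nc\in\partial I_i$ for all $n\ge1$. The map is at a crisis when some $\C_i$ is nonempty. For $c\in\C_i$ put
$$y_c(u)=\tau_c+\tfrac12T''(c)u^2,\qquad u_c=\sqrt{\max\{0,-2\tau_c/T''(c)\}} .$$
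For fixed $u$ and small $\eps$, the point $Tc+\eps y_c(u)$ is outside $I_i$ exactly when $|u|<u_c$. Accordingly, the \emph{hole} at $c$ is $\{c_\eps+\sqrt\eps\,u:|u|<u_c\}$.

The endpoint $T^2c$ is fixed by $T^2$, with multiplier $\mu_c>1$. By Koenigs linearisation, the limit
$$\Psi_c(y)=\lim_{n\to\infty}T^{2n+1}(Tc+\mu_c^{-n}y)$$
exists, and $\Psi_c(\mu_cy)=T^2\Psi_c(y)$.\footnote{If $Tc\in\{0,1\}$, then $\Psi_c$ is defined on one side of $0$. Every term of $\tau_c$ then points inwards, so $u_c=0$. For local arguments we extend $T_\eps$ smoothly past $0$ and $1$.} We divide the hole according to destination:
$$w_{cj}(\eps)=m\{|u|<u_c:\ \Psi_c(\eps y_c(u))\in\B_j\}.$$
The \emph{escape rates} and the \emph{transition rates} are
\begin{equation}\label{rates}
\lambda_i=\sum_{c\in\C_i}2u_c\,h_i(c),\qquad q_{ij}(\eps)=\sum_{c\in\C_i}h_i(c)\,w_{cj}(\eps)\quad(j\ne i).
\end{equation}
Let $Q(\eps)$ be the Markov generator with off-diagonal entries $q_{ij}(\eps)$.

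\begin{proposition}\label{periodic}
The function $w_{cj}$ is continuous and satisfies $w_{cj}(\mu_c\eps)=w_{cj}(\eps)$. It is either identically zero or everywhere positive. If $u_c>0$, it is constant if and only if $\B_j$ has zero or full measure in a small one-sided neighbourhood of $T^2c$ outside $I_i$.
\end{proposition}
\begin{proof}
Let $u_c>0$. The function $\beta(z)=1_{\B_j}(\Psi_c(\tau_ce^z))$ has period $\log\mu_c$. The substitution $s=1-u^2/u_c^2$ gives
$$w_{cj}(e^z)=u_c\int_0^1\beta(z+\log s)(1-s)^{-1/2}\,ds .$$
This is a convolution with an integrable kernel that is positive on a half-line, which gives the first two sentences. It multiplies the Fourier coefficient of $\beta$ at frequency $\theta$ by $u_cB(1+i\theta,\frac12)$. This value of the beta function is never zero. Hence $w_{cj}$ is constant exactly when $\beta$ is constant almost everywhere.
\end{proof}

\section{The induced system}
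From now on $d(x)$ is the distance from $x$ to the critical set of $T_\eps$, so $|DT_\eps(x)|\approx d(x)$. Suppressing $c$ and $\eps$, we write
$$v_n=T_\eps^{n+1}c_\eps,\qquad D_n=|DT_\eps^n(v_0)|,\qquad d_n=d(v_n),\qquad A_n=\sum_{j<n}D_j/d_j .$$

\subsection{Expansion and distortion}
We use three known facts about the unperturbed map. They follow from (A1) and $D_n\to\infty$.

\smallskip
\noindent{\bf (M)} (Ma\~n\'e \cite{M}.) For each $\delta>0$ there is $n_0$ such that $|DT^{n_0}(x)|\ge3$ whenever $d(T^jx)\ge\delta$ for all $j<n_0$.

\noindent{\bf (K)} (Koebe principle \cite{BRSS,SV}.) If $T^n$ maps an interval $V$ diffeomorphically onto a sufficiently short interval, then $|DT^n|\gtrsim|T^nV|/|V|$ at every point that is mapped to the middle half of $T^nV$.

\noindent{\bf (BC)} (Backward contraction \cite[Theorem 1]{BRSS}.) Let $L,A>0$. For all small $\delta$, all $c\in\C$ and all $n\ge1$, every component of $T^{-n}(c-L\delta,c+L\delta)$ that meets the $A\delta^2$-neighbourhood of $T\C$ has length at most $A\delta^2$.

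\begin{lemma}\label{entry}
Let $\eps=0$. There are $\kappa,\delta_1>0$ such that, for all $\delta\le\delta_1$, if $d(T^jx)\ge\delta/8$ for $0\le j<n$ and $d(T^nx)<\delta$, then $|DT^n(x)|\ge\kappa$.
\end{lemma}
\begin{proof}
First suppose that $\delta/8\le d(x)<\delta$ and that $n$ is the first return time to $\{d<\delta\}$. Let $V_n=(c-L\delta,c+L\delta)$, where $c$ is the critical point nearest to $T^nx$, and let $V_j\ni T^jx$ be its successive pull-backs. Since $T\C\cap\C=\emptyset$, for small $\delta$ we have $n\ge2$, and $V_n$ contains no critical value.

If some $V_j$ with $1\le j<n$ contained a critical point, then $V_{j+1}$ would contain a critical value. By (BC) with a small $A$ we would get $V_j\subset\{d<\delta\}$, contrary to the choice of $n$. By (A1), no $V_j$ contains $0$ or $1$. So $T^{n-1}:V_1\to V_n$ is a diffeomorphism. Now (BC) with $A=\sup|T''|$ gives $|V_1|\le A\delta^2$, and (K) gives $|DT^n(x)|\gtrsim\delta\cdot L\delta/\delta^2=L$. Taking $L$ large and then $\delta_1$ small, every such return has derivative at least $1$.

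A general orbit segment as in the statement consists of a first entry into $\{d<\delta\}$ followed by such returns. The first entry satisfies the hypothesis with $2\delta$ in place of $\delta$. Repeating this reduces us to $\delta>\delta_1/2$, where (M) applies.
\end{proof}

\begin{lemma}\label{dist}
Given $y$ and $\eps'$, put $\Delta=|y-v_0|+|\eps'-\eps|\sum_{j\le n}D_j^{-1}$. If $\Delta A_n$ is small, then
$$\frac{DT^j_{\eps'}(y)}{DT^j_\eps(v_0)}=1+O(\Delta A_n)\qquad(j\le n).$$
For $j<n$, the distance from $T^j_{\eps'}y$ to the critical set of $T_{\eps'}$ is $d_j(1+O(\Delta A_n))$.
\end{lemma}
\begin{proof}
The numbers $z_j=|T_{\eps'}^jy-v_j|$ satisfy
$$\frac{z_{j+1}}{D_{j+1}}\le\Big(1+\frac{Cz_j}{d_j}\Big)\frac{z_j}{D_j}+\frac{C|\eps'-\eps|}{D_{j+1}} .$$
By induction, $z_j\lesssim\Delta D_j$ and $\sum_{i<j}z_i/d_i\le1$. Also $|\eps'-\eps|\le\Delta D_j$. At step $j$ the derivative and the distance change by factors $1+O((z_j+|\eps'-\eps|)/d_j)$. These errors sum to $O(\Delta A_n)$.
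\end{proof}

\subsection{The inducing scheme}
Fix $K_0$ larger than twice the sums in (A2). The Appendix imposes one more lower bound on $K_0$, depending only on $T$. Next fix a small $\delta$; the parameter $\eps$ is small in terms of $\delta$. A \emph{scale} is a number $r=2^{-k}\delta$ with $k\ge1$. Put $\Gamma(r)=r^{-1}\log^2r$.

To each $c\in\C$ we attach a \emph{radius} $r_c$, which is a scale or $0$. A scale $r_c$ is \emph{admissible} for $T_\eps$ if, for some $N$,
$$D_N\ge\Gamma(r_c)\qquad\text{and}\qquad\sum_{n<N}d_n^{-1}D_n^{-1/2}\le K_0 .$$
The radius $0$ is admissible if the whole series is at most $K_0$. We use only admissible radii, and no constant below depends on them. If the last sum is at most $K_0$ and $D_n\le\Gamma$ for $n<N$, then
\begin{equation}\label{easy}
\sum_{n<N}D_n^{-1}\le K_0^2,\quad N\le K_0\Gamma^{1/2},\quad A_N\le K_0\Gamma^{3/2},\quad \min_{n<N}d_n\ge K_0^{-1}\Gamma^{-1/2}.
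\end{equation}

Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\chi_{c,r}(x)=\chi(|x-c_\eps|/r)$ and $\chi_{c,0}=0$. The branches of the induced system are indexed by \emph{letters} $e$. Each has a weight $\psi_e$ and a duration $p_e$.
\begin{itemize}
\item The \emph{free} letter has $\psi_e=1-\sum_c\chi_{c,\delta}$ and $p_e=1$.
\item For each $c$ and each scale $r\ge r_c$, the \emph{bound} letter $e=(c,r)$ has $\psi_e=\chi_{c,2r}-\chi_{c,r}$ and $p_e=1+\min\{n:D_n\ge\Gamma(r)\}$.
\end{itemize}
The weight of $(c,r)$ is supported in $r\le|x-c_\eps|\le4r$. Almost everywhere,
$$\sum_e\psi_e=1-\omega,\qquad\text{where }\ \omega=\sum_c\omega_c,\quad\omega_c=\chi_{c,r_c}.$$
A word $\w=e_1\cdots e_k$ has length $|\w|=k$ and duration $p_\w=\sum p_{e_j}$. A point $x$ \emph{follows} $\w$ if $x\in\supp\psi_{e_1}$, $T_\eps^{p_{e_1}}x\in\supp\psi_{e_2}$, and so on.

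\begin{lemma}\label{letters}\text{ }
\begin{enumerate}
\item Let $e=(c,r)$, $p=p_e$ and $x\in\supp\psi_e$. Then
$$p\lesssim r^{-1/2}|\log r|,\qquad|DT_\eps^p(x)|\approx\log^2r,\qquad|D^2T^p_\eps(x)/DT^p_\eps(x)|\lesssim r^{-1}.$$
For $0<j<p$ we have $|DT^j_\eps(x)|\gtrsim r$ and $d(T_\eps^jx)\ge d_{j-1}/2\gtrsim\Gamma(r)^{-1/2}$.
\item There is $\Lambda>1$ such that $|DT_\eps^{p_\w}(x)|\gtrsim\Lambda^{|\w|}$ whenever $x$ follows $\w$.
\item For every small $\eps$, all scales $r_c\ge\eps^{3/5}$ are admissible. Under (A2$'$), so are all scales $r_c\ge\eps|\log\eps|^{\nu+5}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $|T_\eps x-v_0|\lesssim r^2$, $D_{p-1}\approx\Gamma(r)$ and $r^2A_{p-1}\lesssim r^{1/2}|\log r|^3$. So Lemma \ref{dist} applies. By the chain rule, the logarithmic derivative of $DT^p_\eps$ is $O(r^{-1}+rA_{p-1})$. The remaining bounds follow from \eqref{easy}. The constants here do not depend on $\delta$.

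(2) By (M) and continuity, a run of $n$ free letters has derivative at least $a_\delta\Lambda_1^n$, with $a_\delta>0$ and $\Lambda_1>1$. Suppose the run is followed by a bound letter. Then its derivative is also at least $\kappa/2$. For large $n$ this follows from the previous bound. For bounded $n$ it follows from Lemma \ref{entry}, applied with $4\delta$, and continuity in $\eps$. If $\delta$ is small, (1) shows that the run and the bound letter together expand by at least $\max\{2,a_\delta\Lambda_1^n\}$. This is at least $\Lambda^{n+1}$ for a suitable $\Lambda\in(1,\Lambda_1)$. Every word consists of such blocks and a final free run.

(3) For the unperturbed map, let $N$ be the first time with $D_N\ge\eps^{-5/8}$. By \eqref{easy}, $\eps A_N\to0$. By Lemma \ref{dist}, replacing the parameter $0$ by any parameter in $[0,\eps]$ changes $D_n$ for $n\le N$, and $d_n$ for $n<N$, by factors $1+o(1)$. This gives the first claim. Under (A2$'$), use instead the first time $N_c(\eps)$ at which the unperturbed derivative satisfies
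\begin{equation}\label{Nc}
D_N\ge\eps^{-1}|\log\eps|^{-\nu-2}.
\end{equation}
Then $N_c(\eps)\approx|\log\eps|$ and $\eps A_{N_c(\eps)}\lesssim|\log\eps|^{-1}$, and the same argument applies.
\end{proof}

\subsection{Pulling back densities}
Let $\rho$ be a smooth density with compact support in $(0,1)$. Put $R_e\phi=P_\eps^{p_e}(\psi_e\phi)$. Define $\phi_n=0$ for $n<0$, $\phi_0=\rho$, and
\begin{equation}\label{pull}
\phi_n=\sum_eR_e\phi_{n-p_e}\quad(n\ge1),\qquad \rho_n=\phi_n+\sum_e\sum_{0<j<p_e}P^j_\eps(\psi_e\phi_{n-j}).
\end{equation}
Thus $\phi_n$ is the mass that completes a letter at time $n$, and $\rho_n$ also includes the mass in the middle of a letter. Direct substitution gives
\begin{equation}\label{duh}
\rho_{n+1}=P_\eps(\rho_n-\omega\phi_n),\qquad\text{hence}\qquad P_\eps^n\rho=\rho_n+\sum_{k<n}P_\eps^{n-k}(\omega\phi_k).
\end{equation}
In particular $0\le\phi_n\le\rho_n\le P_\eps^n\rho$. Let $p_*=\sup_ep_e\le\infty$.

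\begin{proposition}\label{key}\text{ }
\begin{enumerate}
\item $\|\phi_n\|_\infty\lesssim1+\Lambda^{-n/(2p_*)}\|\rho'\|_1$.
\item Fix $\rho$, and let $n$, $\eps$ and the radii vary. The functions $\phi_n$ are equicontinuous, the functions $\rho_n$ stay in a compact subset of $L^1$, and $\int_{\{d<s\}}(\rho_n-\phi_n)=O(s^{3/2})$.
\item There is a compact set $\mathcal K$ of densities with the following property. If all radii $r_c=0$ are admissible for $T_\eps$, then $\dist(P_\eps^ng,\mathcal K)\to0$ in $L^1$ as $n\to\infty$, for every density $g$.
\end{enumerate}
\end{proposition}
\begin{proof}
Each $R_e$ preserves the absolutely continuous functions that vanish at $0$ and $1$. For such functions,
\begin{equation}\label{der}
(R_e\phi)'=R_e\big(\phi'/DT_\eps^{p_e}\big)+P_\eps^{p_e}(\xi_e\phi),\qquad\xi_e=\big(\psi_e/DT_\eps^{p_e}\big)' .
\end{equation}
For $e=(c,r)$, Lemma \ref{letters}(1) gives $|\xi_e|\lesssim(r\log^2r)^{-1}$ and $\|\xi_e\|_1\lesssim(\log r)^{-2}$. The last bound is summable over the scales. Hence
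$$\Xi=\sum_e|\xi_e|\qquad\text{and}\qquad\Xi_*=\sum_eP_\eps^{p_e}|\xi_e|$$
are \emph{uniformly integrable}: for every $\eta>0$ each is the sum of a function bounded by $C_\eta$ and a function of $L^1$ norm at most $\eta$. Here $C_\eta$ does not depend on $\eps$ or the radii.

\emph{Step 1: the operator $R=\sum_eR_e$ is power bounded on $L^\infty$.} It is a positive contraction of $L^1$. Iterating \eqref{der} and using Lemma \ref{letters}(2), we get
$$\|(R^k\phi)'\|_1\le C\Lambda^{-k}\|\phi'\|_1+C\sum_{j<k}\Lambda^{j-k}\int\Xi\,|R^j\phi| .$$
Each integral is at most $\eta\|(R^j\phi)'\|_1+C_\eta\|\phi\|_1$. For small $\eta$, induction gives
$$\|R^k\phi\|_\infty\le\|(R^k\phi)'\|_1\lesssim\|\phi'\|_1 .$$
Letting $\phi\uparrow1$ with $\|\phi'\|_1\le2$, we obtain $\|R^k1\|_\infty\lesssim1$.

\emph{Step 2: proof of (1).} Let $R_\w$ be the composition of the $R_e$ along $\w$; the empty word gives the identity. Differentiating \eqref{pull} and iterating, we find
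\begin{equation}\label{point}
|\phi_n'|\le G_n+\sum_{j\ge1}\|\phi_{n-j}\|_\infty\,\Theta_j,
\end{equation}
where
$$G_n=C\sum_{p_\w=n}\Lambda^{-|\w|}R_\w|\rho'|,\qquad\Theta_j=C\sum_{p_\w+p_e=j}\Lambda^{-|\w|}R_\w P_\eps^{p_e}|\xi_e| .$$
Put $\beta=\Lambda^{1/(2p_*)}\ge1$. Since $p_\w\le p_*|\w|$,
$$\sum_n\beta^n\|G_n\|_1\le C_1\|\rho'\|_1,\qquad\sum_j\beta^j\Theta_j\le\Theta:=C_1\sum_k\Lambda^{-k/2}R^k\Xi_* .$$
By Step 1, $\Theta$ is uniformly integrable. Fix $\eta>0$ such that $\int_J\Theta\le\frac12$ for every interval $J$ of length $\eta$. Since $\|\phi_n\|_1\le1$, we have $\sup_J\phi_n\le\eta^{-1}+\int_J|\phi_n'|$. Together with \eqref{point}, this gives by induction
$$\|\phi_n\|_\infty\le2\eta^{-1}+2C_1\beta^{-n}\|\rho'\|_1 .$$

\emph{Step 3: proof of (2).} By Step 1, $G_n\lesssim\|\rho'\|_\infty$. So $|\phi_n'|\le C_\rho(1+\Theta)$, which gives equicontinuity.

In the formula for $\rho_n$, the scales $r<r_1$ contribute $O(\sum_{r<r_1}r^{1/2}|\log r|)$ in $L^1$. There are boundedly many other terms, and they range in a compact set by (F) and the Arzel\`a--Ascoli theorem. Hence the $\rho_n$ form a totally bounded set.

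Finally, fix $c$ and $j\ge1$. The letters $(c,r)$ with $p_e>j$ have $\Gamma(r)>D_{j-1}$, so their terms with index $j$ have total mass $O(D_{j-1}^{-3/4})$. They meet $\{d<s\}$ only if $d_{j-1}\le2s$. Summing over the indices that occur,
$$\sum_{d_j\le2s}D_j^{-3/4}\le(2s)^{3/2}\sum_j\big(d_j^{-1}D_j^{-1/2}\big)^{3/2}\le(2sK_0)^{3/2}.$$

\emph{Step 4: proof of (3).} Here $\rho_n=P_\eps^n\rho$. Let $S=\limsup_n\|\phi_n\|_\infty$. By \eqref{point} and dominated convergence, $|\phi_n'|\le S\Theta+o(1)$, with the error measured in $L^1$. So $S\le\eta^{-1}+S/2$. Therefore all limit points of $(\phi_n)$ lie in a compact set $\mathcal A\subset C[0,1]$ that depends neither on $\rho$ nor on $\eps$.

Insert arbitrary elements of $\mathcal A$ in the formula for $\rho_n$, and let $\eps$ vary. As in Step 3, the resulting functions have compact closure in $L^1$. Let $\mathcal K$ be the set of densities in this closure. Then $\dist(\rho_n,\mathcal K)\to0$. Since $P_\eps$ is a contraction, this extends from $\rho$ to all densities.
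\end{proof}

We will use the theorem of Lasota, Li and Yorke \cite{LLY}. If a compact subset of $L^1$ attracts all densities under a Markov operator $P$, then $P$ permutes finitely many disjointly supported densities $h_i$, and every $g\in L^1$ satisfies $\|P^n(g-\sum\alpha_i(g)h_i)\|_1\to0$ for suitable numbers $\alpha_i(g)$.

\begin{proof}[Proof of Lemma \ref{attr}]
Take $\eps=0$ and all radii $0$. The theorem just quoted applies, and the permutation is trivial by (A3). So $P^ng\to\sum\alpha_i(g)h_i$.

Since $\int\rho_n=1$, formula \eqref{pull} bounds the number $S$ of Step 4 from below. As $\mathcal A$ is equicontinuous, there is $\eta_1>0$, independent of $\rho$, such that $\lim P^n\rho\ge\eta_1$ on some interval of length $\eta_1$. Letting $\rho\to h_i$, we get $h_i\ge\eta_1$ on an interval $J$.

Then $h_i$ is bounded below on each interval $T^nJ$. Also $P^n1_J\to|J|h_i$, so $\int_{T^nJ}h_i\to1$. Hence the support $I_i$ is an interval, and $h_i$ is bounded below on compact subsets of its interior. Invariance gives $TI_i=I_i$ and $\alpha_i(g)=\lim\int_{T^{-n}I_i}g=\int_{\B_i}g$.

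A preimage in $I_i$ of an endpoint is a critical point or an endpoint. So each endpoint is periodic or postcritical, and is not critical by (A1) and (A2).

By Proposition \ref{key}(2), the averages of $P^n\rho$ over $(c-s,c+s)$ are bounded and converge as $s\to0$, uniformly in $n$. Take $\rho$ supported in $I_i$ and let $n\to\infty$. This shows that $h_i(c)$ exists and is finite. It is positive because $c$ is interior to $I_i$.
\end{proof}

\section{The problem of the original smooth system}
\subsection{The problem}
We want to show that $Q(\eps)$ governs the dynamics of $T_\eps$. By Proposition \ref{periodic}, the generators $Q(\eps)$ lie in a compact set of generators which all have the same transition graph. When this graph has exactly one closed communicating class, let $\pi(\eps)$ be the stationary law and put
$$h^*_\eps=\sum_j\pi_j(\eps)h_j .$$
In that case $(e^{tQ(\eps)})_{ij}\to\pi_j(\eps)$ as $t\to\infty$, uniformly in $\eps$.

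For example, let $\ell=2$, let $I_1$ and $I_2$ share an endpoint, and suppose that all points of $\C_1\cup\C_2$ land on it. Then $q_{12}=\lambda_1$ and $q_{21}=\lambda_2$. If these are positive, $\pi_1/\pi_2=\lambda_2/\lambda_1$ is the limiting ratio of the measures of the holes.

\subsection{Main result and the strategy of the proof}
\begin{theorem}\label{main}
Let $T$ satisfy (A1)--(A3), let $T_\eps$ be any smooth perturbation, and let $\rho$ be any density. The following hold as $\eps\to0$.
\begin{enumerate}
\item Let $U$ be a sufficiently small neighbourhood of $I_i$, and let $\rho$ be supported in $I_i$. For $t>0$, the $\rho$-measure of the points whose $T_\eps$-orbit stays in $U$ up to time $t/\sqrt\eps$ tends to $e^{-\lambda_it}$.
\item For $t>0$,
$$\Big\|P_\eps^{\lfloor t/\sqrt\eps\rfloor}\rho-\sum_{i,j}\Big(\int_{\B_i}\rho\Big)\big(e^{tQ(\eps)}\big)_{ij}\,h_j\Big\|_1\to0 .$$
For $0<t_1<\dots<t_k$, the $\rho$-measure of the points that lie in $I_{j_s}$ at time $\lfloor t_s/\sqrt\eps\rfloor$, for all $s\le k$, differs by $o(1)$ from the corresponding probability for the Markov chain with generator $Q(\eps)$ and initial law $(\int_{\B_i}\rho)_i$.
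\end{enumerate}
Assume in addition (A2$'$), and that the chain has exactly one closed class.
\begin{enumerate}\setcounter{enumi}{2}
\item If $n_\eps\sqrt\eps\to\infty$ and $n_\eps\le\eps^{-1}|\log\eps|^{-\nu-6}$, then $\|P_\eps^{n_\eps}\rho-h_\eps^*\|_1\to0$.
\item If (B) holds, there is a set $\E$ with $m([0,\eps]\setminus\E)\lesssim\eps/|\log\eps|$ and the following property. For $\eps\in\E$, the map $T_\eps$ has a unique invariant density $h_\eps$, and $P_\eps^n\rho\to h_\eps$ in $L^1$ as $n\to\infty$. Moreover
$$\lim_{\E\ni\eps\to0}\|h_\eps-h_\eps^*\|_1=0 .$$
\end{enumerate}
\end{theorem}

\begin{remark}
At a band merging of the quadratic family, or at the end of a periodic window, the critical point lands on a repelling cycle. So (1) and (2) apply to a suitable iterate. Condition (B) holds by \cite{Le}, and at the first band merging all four parts apply. The exceptional set in (4) cannot be removed, by \cite{GS,Ly}. The time range in (3) is optimal in general up to the logarithm, by \cite{DK}.
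\end{remark}

\begin{remark}[The invariant density need not converge]
By \cite{BMS} there is a real quintic, with critical points $x_1,x_3,x_4,x_6$, that maps points $x_0<\dots<x_7$ to
$$x_2,\ x_0,\ x_2,\ x_7,\ x_0,\ x_5,\ x_7,\ x_5$$
respectively. Let $T$ be its restriction to its maximal invariant interval. It satisfies (A1), (A2$'$) and (A3), with $I_1=[x_0,x_2]$ and $I_2=[x_5,x_7]$. Take $T_\eps=T+\eps X$, where $X$ is supported near $\C$, does not vanish on $\C$, and has $X(x_1)<0<X(x_6)$. Then $\tau_c=X(c)$.

Both basins have positive measure just to the right of $x_2$ and just to the left of $x_5$. By Proposition \ref{periodic}, $q_{12}$ and $q_{21}$ are positive and non-constant. Multiplying $X(x_1)$ by $s>0$ replaces $q_{12}(\eps)$ by $\sqrt s\,q_{12}(s\eps)$ and leaves $q_{21}$ unchanged. If $q_{21}/q_{12}$ has a limit for two values $s,s'$, then $\log(s/s')$ is a period of $z\mapsto q_{12}(e^z)$. So for all $s$ outside a discrete set, $\pi(\eps)$ has no limit. As $\pi$ is uniformly continuous in $\log\eps$, the density $h_\eps$ then has no limit along any set of density one.
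\end{remark}

The proof has three steps.
\begin{enumerate}
\item We remove the mass that comes within distance of order $\sqrt\eps$ of $\C_i$. The rest stays near $I_i$ and is close to a multiple of $h_i$. Proposition \ref{key} upgrades this to a pointwise estimate at $\C_i$, which gives the flux.
\item We follow the removed mass past the repelling endpoint of $I_i$. This leads to a renewal equation, whose solution is the Markov chain.
\item For longer times we use smaller radii. Proposition \ref{key} keeps the evolving density in a compact set, from which the preceding steps can be restarted.
\end{enumerate}

\section{Proof of Theorem \ref{main}}
We first prove three lemmas. Fix $i$ and a large constant $K>\max_cu_c$. In these lemmas the radii are
$$r_c\in[K\sqrt\eps,2K\sqrt\eps)\quad(c\in\C_i),\qquad r_c\in[\eps^{3/5},2\eps^{3/5})\quad(c\notin\C_i).$$
They are admissible by Lemma \ref{letters}(3). By Lemma \ref{letters}(1), mass in the middle of a letter is at distance $\gg\sqrt\eps$ from the critical set. Hence $\omega\phi_n=\omega\rho_n$.

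\begin{lemma}\label{trap}
If $K$ is large, there is an interval $J_\eps$, with endpoints within $O(\eps)$ of those of $I_i$, such that $T_\eps(J_\eps\cap\{\omega<1\})\subset J_\eps$.
\end{lemma}
\begin{proof}
Let $B=1+\sup|X|$. Choose real numbers $k_z$, for the two endpoints $z$ of $I_i$, such that
\begin{itemize}
\item $|T'(z)|k_z>k_{Tz}+B$ if $Tz\in\partial I_i$;
\item $k_z<-B$ if the orbit of $z$ enters the interior of $I_i$.
\end{itemize}
On a cycle in $\partial I_i$ this is possible because the cycle is repelling. If $z$ is sent to a fixed endpoint, take $k_z$ large. If $z\mapsto z'\mapsto\operatorname{int}I_i$, choose $k_z$ first and then $k_{z'}$ very negative.

Define $J_\eps$ by moving each endpoint $z$ inwards by the signed distance $k_z\eps$. Then $T_\eps$ maps into $J_\eps$ the endpoints of $J_\eps$, the points $c_\eps\in J_\eps$ with $c\notin\C_i$, and, if $K$ is large, the points $c_\eps\pm K\sqrt\eps$ with $c\in\C_i$. The extreme values of $T_\eps$ on $J_\eps\setminus\bigcup_{c\in\C_i}(c_\eps-K\sqrt\eps,c_\eps+K\sqrt\eps)$ are attained at such points.
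\end{proof}

Put $W_i=\eps^{-1/2}\sum_{c\in\C_i}h_i(c)\int\omega_c$. This number is bounded as $\eps\to0$.

\begin{lemma}\label{flux}
Let $\rho$ be a smooth density with compact support in the interior of $I_i$. Let $t>0$ and $n_\eps\to\infty$. Then $\|\omega\phi_n\|_1=O(\sqrt\eps)$ for all $n$. Uniformly for $n_\eps\le n\le t/\sqrt\eps$ we have, in $L^1$,
$$\rho_n=e^{-W_in\sqrt\eps}\,h_i+o(1),\qquad\omega\phi_n=e^{-W_in\sqrt\eps}\sum_{c\in\C_i}h_i(c)\,\omega_c+o(\sqrt\eps).$$
\end{lemma}
\begin{proof}
The first claim follows from Proposition \ref{key}(1). Put $a_n=\int\rho_n$. By Lemma \ref{trap} and \eqref{duh}, $\rho_n$ is supported in $J_\eps$. The $\rho_n$ lie in a compact set, so $\Pi\rho_n=a_nh_i+o(1)$ uniformly in $n$. For fixed $k$, \eqref{duh} and (F) give $\rho_{n+k}=P^k\rho_n+o(1)$ and $a_{n+k}=a_n+o(1)$, again uniformly in $n$. Finally, $P^k\to\Pi$ uniformly on compact sets. Letting $\eps\to0$ and then $k\to\infty$, we obtain
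$$\sup_{n\ge n_\eps}\|\rho_n-a_nh_i\|_1\to0 .$$

Let $c\in\C_i$. By Proposition \ref{key}(2), the values of $\phi_n$ on $\supp\omega_c$ differ from the average of $\rho_n$ over $(c-s,c+s)$ by an amount that is uniformly small when $s$ is small and $\eps\ll s^2$. Letting $\eps\to0$ and then $s\to0$, we get $\phi_n=a_nh_i(c)+o(1)$ on $\supp\omega_c$, uniformly for $n\ge n_\eps$. The other critical points contribute $O(\eps^{3/5})$ to $\|\omega\phi_n\|_1$. Thus
$$a_{n+1}=(1-W_i\sqrt\eps)a_n+o(\sqrt\eps)\qquad(n\ge n_\eps).$$
We may assume $n_\eps=o(\eps^{-1/2})$, so that $a_{n_\eps}\to1$. Hence $a_n=e^{-W_in\sqrt\eps}+o(1)$.
\end{proof}

Let $N=\lceil\eps^{-1/4}\rceil$. By \eqref{duh} and Lemma \ref{flux}, $P_\eps^n\rho=h_i+o(1)$ for $1\ll n\le N$. Approximating $h_i$ by $\rho$, and using (F) for bounded $n$, we get
\begin{equation}\label{short}
\max_{n\le N}\|P_\eps^nh_i-h_i\|_1\to0 .
\end{equation}
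This holds for every $i$. Together with $P^k\to\Pi$, it implies that, uniformly for $g$ in a compact subset of $L^1$,
\begin{equation}\label{relax}
P_\eps^ng=\Pi g+o(1)\qquad(N/2\le n\le N).
\end{equation}

\begin{lemma}\label{pass}
For $c\in\C_i$ put $g_c=\big(\eps^{-1/2}\int\omega_c-2u_c\big)h_i$. Then
$$\Big\|P_\eps^N\Big(\eps^{-1/2}\omega_c-g_c-\sum_jw_{cj}(\eps)h_j\Big)\Big\|_1\to0 .$$
If $U$ is a sufficiently small neighbourhood of $I_i$ and $\tilde P_\eps g=1_UP_\eps g$, then also $\|\tilde P_\eps^N(\eps^{-1/2}\omega_c-g_c)\|_1\to0$.
\end{lemma}
\begin{proof}
Let $b_\eps$ be the fixed point of $T_\eps^2$ that continues $b=T^2c$. Differentiating its defining equation gives
$$\partial_\eps b_\eps|_{\eps=0}=-\sum_{k\ge0}\frac{X(T^kb)}{DT^{k+1}(b)} .$$
Hence Taylor's formula gives, in $C^1$ on $|u|\le4K$,
$$\eps^{-1}\big(T_\eps^2(c_\eps+\sqrt\eps\,u)-b_\eps\big)\to T'(Tc)\,y_c(u).$$
Near $b_\eps$, the map $T_\eps^2$ is linear in a coordinate $\zeta_\eps$ with $\zeta_\eps(b_\eps)=0$ and $\zeta_\eps'(b_\eps)=1$. This coordinate depends continuously on $\eps$ in $C^1$, and $\Psi_c(y)=\zeta_0^{-1}(T'(Tc)y)$ for small $y$. The multiplier is $\mu_c+O(\eps)$.

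Fix a small $z_0>0$, and let $n$ be the largest integer with $z:=\mu_c^n\eps\le z_0$. Since $n=O(|\log\eps|)$,
$$T_\eps^{2n+2}(c_\eps+\sqrt\eps\,u)-\Psi_c(z\,y_c(u))\to0\quad\text{in }C^1\text{ on }|u|\le4K .$$
By (F), $P_\eps^{2n+2}(\eps^{-1/2}\omega_c)$ is within $o(1)$ of the density $g$ of the image of $\chi(|u|\sqrt\eps/r_c)\,du$ under $u\mapsto\Psi_c(zy_c(u))$. These $g$ range in a compact subset of $L^1$, because $z\in[z_0/\mu_c,z_0]$ and $r_c/\sqrt\eps\in[K,2K]$.

The points with $|u|\ge u_c$ land in $I_i$. On $|u|<u_c$ the weight $\chi$ equals $1$, and the points landing in $\B_j$ have measure $w_{cj}(z)=w_{cj}(\eps)$. So $\Pi g=g_c+\sum_jw_{cj}(\eps)h_j$. Now \eqref{short} and \eqref{relax} give the first claim.

For the second, let $U$ be so small that, on the outer side of $b$, it ends well inside the domain of $\zeta_0$. Take $z_0$ so small that the passage just described occurs in $U$. The part of $g$ outside $I_i$ is driven out of $U$ by the repelling point $b$. Up to arbitrarily small mass, this takes a bounded time. By Lemma \ref{trap} and \eqref{duh}, the part inside $I_i$ stays in $U$ for $N$ steps, up to mass $o(1)$, and so does $g_c$. By \eqref{short} and \eqref{relax}, the two evolve to within $o(1)$ of each other.
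\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with (2). Put $W_{ij}=q_{ij}(\eps)$ for $j\ne i$, and define $W_{ii}$ by $\sum_jW_{ij}=W_i$. Insert Lemmas \ref{flux} and \ref{pass} into \eqref{duh}. The terms with $k<N$ or $n-k<N$ have total norm $O(N\sqrt\eps)=o(1)$. Approximate $h_i$ by smooth densities, and use \eqref{short} for $n\le N$. We obtain, in $L^1$ and uniformly for $n\le t/\sqrt\eps$,
\begin{equation}\label{renew}
P_\eps^nh_i=e^{-W_in\sqrt\eps}h_i+\sqrt\eps\sum_{k<n}e^{-W_ik\sqrt\eps}\sum_jW_{ij}\,P_\eps^{n-k}h_j+o(1).
\end{equation}
Since $Q(\eps)=(W_{ij})-\operatorname{diag}(W_i)$, the functions $f_i(t)=\sum_j(e^{tQ(\eps)})_{ij}h_j$ satisfy
$$f_i(t)=e^{-W_it}h_i+\int_0^te^{-W_is}\sum_jW_{ij}f_j(t-s)\,ds .$$
So the functions $f_i(n\sqrt\eps)$ also satisfy \eqref{renew}. Gronwall's inequality gives $P_\eps^nh_i=f_i(n\sqrt\eps)+o(1)$ uniformly. By \eqref{relax}, this proves the first statement of (2) for every $\rho\in L^1$, uniformly on compact sets. The second follows by induction on $k$, because multiplication by $1_{I_j}$ sends $\sum_ia_ih_i$ to $a_jh_j$.

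For (1), note that $J_\eps\subset U$, so \eqref{duh} also holds with $\tilde P_\eps$ in place of $P_\eps$. By the second claim of Lemma \ref{pass}, \eqref{renew} then holds for $\tilde P_\eps$ with $W_{ii}=W_i-\lambda_i$ and $W_{ij}=0$ for $j\neq i$. Gronwall's inequality gives $\tilde P_\eps^nh_i=e^{-\lambda_in\sqrt\eps}h_i+o(1)$. For a density $\rho$ on $I_i$ we have $\tilde P_\eps^N(\rho-h_i)\to0$. Integration proves (1).

For (3) and (4) we use the following consequence of (2). For every compact set $\mathcal K'\subset L^1$ and every $\eta>0$ there is $t$ such that, for all small $\eps$,
\begin{equation}\label{restart}
\sup_{g\in\mathcal K'}\Big\|P_\eps^{\lfloor t/\sqrt\eps\rfloor}g-\Big(\int g\Big)h_\eps^*\Big\|_1\le\eta .
\end{equation}

To prove (3), we may take $\rho$ smooth and compactly supported in $(0,1)$. Use admissible radii $r_c\approx\eps|\log\eps|^{\nu+5}$. By \eqref{duh} and Proposition \ref{key}(1),
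$$\|P_\eps^n\rho-\rho_n\|_1=O(|\log\eps|^{-1})\qquad(n\le n_\eps).$$
The $\rho_n$ lie in a compact set. Apply \eqref{restart} to $\rho_n$ with $n=n_\eps-\lfloor t/\sqrt\eps\rfloor$, and let $\eta\to0$.

To prove (4), let $\E$ be the set given by Lemma \ref{excl} below, restricted to small $\eps$. For $\eps\in\E$ the radii $0$ are admissible. Let $\eta\in(0,1)$. By Proposition \ref{key}(3) and \eqref{restart}, for all small $\eps\in\E$,
$$\limsup_{n\to\infty}\|P_\eps^ng-h_\eps^*\|_1\le\eta\qquad\text{for every density }g .$$
The theorem of Lasota, Li and Yorke applies to $P_\eps$. Each of the disjointly supported densities that it provides is within $\eta$ of $h_\eps^*$. Two of them would be at distance $2$, so there is only one, $h_\eps$. It attracts every density, and $\|h_\eps-h_\eps^*\|_1\le\eta$.
\end{proof}

\section{Appendix}
Here we show that the radii $0$ are admissible for most parameters. Results of this kind go back to \cite{BC,T1}. We need several critical points, density one and uniform constants at the same time, and Proposition \ref{key} gives a short proof.

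Assume (A2$'$) and (B). Put $\sigma_j=\gamma(j+1)^{-\nu-4}$. Call $\eps$ \emph{$n$-good} if, for every $c\in\C$,
$$D_j\ge\gamma e^{\sqrt j}\quad(j\le n),\qquad d_j\ge\sigma_j\quad(j<n).$$
Here $\gamma>0$ is so small that $T$ satisfies these bounds for all $j$ with $2\gamma$ in place of $\gamma$. We require $K_0\ge\sum_j\sigma_j^{-1}(\gamma e^{\sqrt j})^{-1/2}$. Let $\E$ be the set of parameters that are $n$-good for all $n$. For these, the radii $0$ are admissible.

\begin{lemma}\label{excl}
For small $\eps_0$, $\ m([0,\eps_0]\setminus\E)\lesssim\eps_0/|\log\eps_0|$.
\end{lemma}
\begin{proof}
Let $N_c=N_c(\eps_0)\approx|\log\eps_0|$ be as in \eqref{Nc}. By the proof of Lemma \ref{letters}(3), every $\eps\in[0,\eps_0]$ satisfies the bounds above for $c$ up to time $N_c$. So we need only consider $n\ge\min_cN_c$, and such $n$ are large. Write $\sigma=\sigma_n$.

\emph{Expansion.} Let $\eps$ be $n$-good. Radii $r_c\in(\sigma/8,\sigma/4]$ are admissible, and they give $p_*\lesssim\log^2n$. An orbit segment of length $k$ in $\{d\ge\sigma/2\}$ follows a word whose last letter may be incomplete. By Lemma \ref{letters},
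\begin{equation}\label{grow}
|DT_\eps^k|\gtrsim\sigma\Lambda^{k/p_*}\quad\text{along such a segment.}
\end{equation}
In particular, $d_n\ge\sigma$ implies $D_{n+1}\ge\gamma e^{\sqrt{n+1}}$. So an $n$-good parameter that is not $(n+1)$-good belongs, for some $c$ with $N_c\le n$, to
$$Z=\{\eps\in[0,\eps_0]:\ \eps\text{ is $n$-good and }d_n(c,\eps)<\sigma\}.$$
It suffices to prove $m(Z)\lesssim\eps_0n^{-2}$ and to sum over $n\ge N_c$.

\emph{Parameter windows.} Put $k=\max\{N_c,\,n-\lfloor n^{1/3}\rfloor\}$ and $l=n-k$. For $\eps\in Z$ define a window $\Omega\ni\eps$ as follows.
\begin{itemize}
\item If $k=N_c$, let $\Omega=[0,\eps_0]$. Then $|\Omega|D_k\approx|\log\eps_0|^{-\nu-2}\gtrsim n^{-\nu-2}$.
\item If $k>N_c$, let $\Omega=\{\eps'\in[0,\eps_0]:|\eps'-\eps|<\sigma^4/D_k\}$. By \eqref{grow}, $D_j\lesssim D_k/\sigma$ for $j\le k$. Taking $j=N_c$ shows that $\sigma^4/D_k\le\eps_0$, so $|\Omega|D_k\approx\sigma^4$. Also $|\Omega|A_k\lesssim n\sigma^2$, which is small.
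\end{itemize}
In both cases Lemma \ref{dist} shows that each $D_j$, $j\le k$, is constant on $\Omega$ up to a factor $2$. With $v_{-1}=c_{\eps'}$, the chain rule gives
$$\frac{dv_k}{d\eps'}=DT_{\eps'}^k(v_0)\sum_{j=0}^k\frac{(\partial_{\eps'}T_{\eps'})(v_{j-1})}{DT_{\eps'}^j(v_0)} .$$
On $\Omega$ the $j$th term is $O(e^{-\sqrt j})$. So the sum tends uniformly to $\tau_c\ne0$ as $\eps_0\to0$. Thus $\eps'\mapsto v_k(\eps')$ maps $\Omega$ monotonically, with bounded distortion, onto an interval $J$ with $|J|\approx|\Omega|D_k$.

\emph{Freezing the parameter.} For $\eps'\in\Omega$ and $j\le l$,
$$|T_\eps^j(v_k(\eps'))-v_{k+j}(\eps')|\le C^{l}|\Omega|\lesssim C^{n^{1/3}}e^{-\sqrt{n/2}}=o(\sigma),$$
and the critical points move by $o(\sigma)$. So if $\eps'\in\Omega\cap Z$, then $v_k(\eps')$ lies in
$$Y=\{x\in J:\ d(T_\eps^jx)\ge\sigma/2\text{ for }j<l,\ \ d(T_\eps^lx)<2\sigma\}.$$
Approximate $1_J/|J|$ by smooth densities $\rho$ with $\|\rho'\|_1\le3/|J|$. Orbits from $Y$ meet only points with $\omega=0$ before time $l$, so \eqref{duh} gives $\rho_l\ge P_\eps^l(1_Y\rho)$. Mass in the middle of a letter is at distance at least $\sigma_{p_*}/2>2\sigma$ from the critical set. Hence $\rho_l=\phi_l$ on $\{d<2\sigma\}$, and Proposition \ref{key}(1) gives
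$$\frac{m(\Omega\cap Z)}{|\Omega|}\lesssim\frac{m(Y)}{|J|}\lesssim\sigma\Big(1+\frac{\Lambda^{-l/(2p_*)}}{|J|}\Big).$$
If $k=N_c$, the right side is $O(\sigma n^{\nu+2})=O(n^{-2})$. If $k>N_c$, then $l=\lfloor n^{1/3}\rfloor$ and $|J|\approx\sigma^4$, so it is $O(\sigma)$.

Every compact subset of $Z$ is covered by finitely many windows with no point in more than two of them. Therefore $m(Z)\lesssim\eps_0n^{-2}$.
\end{proof}

\end{document}
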